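\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,xspace,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tcycle}{$T$-\textsc{Cycle}\xspace}
\newcommand{\ham}{\textsc{Hamiltonicity}\xspace}
\newcommand{\eps}{\varepsilon}

\title{A Subexponential FPT Algorithm for {\sc $T$-Cycle} on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \tcycle problem asks whether an undirected $n$-vertex graph has a simple cycle through $k$ given terminals. It has been known since 2012 to be solvable in time $2^k n^{O(1)}$, and subexponential dependence on $k$ was recently achieved for planar graphs. We prove three results for \emph{all} graphs. (i) If a cycle with $k$ marked edges has $k(\log\log k)^{O(1)}$ disjoint chords joining distinct pairs of its segments, then a second cycle passes through the marked edges. (ii) \tcycle reduces, in randomized subexponential time, to \ham on graphs with $k(\log\log k)^{O(1)}$ edges. (iii) Combined with the recent subexponential algorithms for \ham, the reduction solves \tcycle in randomized time $2^{O(k/\log^{\delta}k)}n^{O(1)}$ for a constant $\delta>0$.
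\end{abstract}

\section{Introduction}

Which sets of vertices lie on a common cycle? The question has been studied in graph theory since the theorem of Dirac~\cite{Dirac}. Its algorithmic form is \tcycle: the input is an undirected $n$-vertex graph $G$ and a set $T$ of $k$ \emph{terminals}, and we must decide whether some simple cycle contains $T$. The length of the cycle need not be bounded in terms of $k$.

Fixed-parameter tractability follows from the work of Robertson and Seymour~\cite{RS}, and Kawarabayashi~\cite{Kaw} obtained a doubly exponential dependence on $k$. Bj\"orklund, Husfeldt and Taslaman~\cite{BHT} gave a randomized $2^kn^{O(1)}$-time algorithm, and Wahlstr\"om~\cite{Wah} reached the same bound with determinants. We know of no faster published algorithm for general graphs. For planar graphs, Gahlawat, Rathod and Zehavi~\cite{GRZ} achieved time $2^{O(\sqrt k\log k)}n$, and suggested that their rerouting arguments might bear on general graphs too.

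The case $T=V(G)$ is \ham, so a subexponential algorithm for general graphs was considered impossible on the grounds of the Exponential Time Hypothesis. Manuscripts from 2026 report that this hypothesis is false and that \ham can be solved in time $2^{o(n)}$; see~\cite{ALSX} for an account. These results do not settle \tcycle, where both the graph and the solution may be far larger than $k$. Our first result shows that planarity is not needed for subexponential time.

\begin{theorem}\label{thm:main}
On general graphs, \tcycle has a randomized algorithm with one-sided error that runs in time $2^{O(k/\log^{\delta}k)}\, n^{O(1)}$, where $\delta=1/4000$.
\end{theorem}

The only recent result used in the proof is the algorithm for \ham (Proposition~\ref{prop:ham}). Our work lies in the following reduction, which does not depend on it.

\begin{theorem}\label{thm:sparse}
There are a constant $c$ and a randomized algorithm that, given an instance of \tcycle with $k\ge16$ and a number $\lambda\ge c(\log\log k)^c$, runs in time $2^{O(k/\lambda)}n^{O(1)}$ and outputs $2^{O(k/\lambda)}$ graphs, each with $O(k\lambda^{700})$ vertices and edges. For a no-instance, none of them is Hamiltonian. For a yes-instance, one of them is Hamiltonian with probability at least $0.9$.
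\end{theorem}

Thus a running time $2^{O(k/\log^\delta k)}n^{O(1)}$, for some $\delta>0$, is possible for \tcycle if and only if it is possible for $T=V(G)$. At the other extreme, $\lambda=k$, the algorithm outputs a single graph and is a randomized polynomial kernel.

\subsection{Related Problems}

The closest earlier work is by Ajaykrishnan, Lokshtanov, Saurabh and Xue~\cite{ALSX}, who find a path on $k$ vertices, or a cycle on at least $k$ vertices, in an undirected graph in time $2^{o(k)}n^{O(1)}$. They sparsify the short excursions of a canonical solution, extending sparsification methods for \ham due to themselves and to Koana, Kumabe and Nederlof. Their argument uses the fact that the solution has $O(k)$ vertices, which has no counterpart in our problem. They also show that a deterministic algorithm of this kind for directed paths would imply $\mathrm{FPT}=\mathrm{W}[1]$. So subexponential time for \ham does not pass automatically to its parameterized generalizations. On directed graphs, \tcycle is NP-hard already for $k=2$~\cite{FHW}.

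\subsection{Techniques}

A \emph{chord system} consists of a cycle $C$, a nonempty set of \emph{marked} edges of $C$, and a set of vertex-disjoint chords. Its \emph{segments} are the paths left when the marked edges are deleted from $C$. A \emph{rerouting} is a cycle other than $C$ that contains all marked edges. The combinatorial core of the paper is the following theorem.

\begin{theorem}\label{thm:reroute}
There is a constant $c$ such that the following holds for $k\ge16$. If a chord system has $k$ marked edges, and at least $ck(\log\log k)^c$ pairs of segments are joined by chords, then it has a rerouting.
\end{theorem}

In the plane one finds a rerouting locally, among three parallel segments~\cite{GRZ}; we use that idea in Lemma~\ref{lem:squares}. A general chord system may have large girth, so the rerouting has to be built globally. The theorem is related to Thomassen's work on second Hamiltonian cycles~\cite{Tho}, but the proof is different. It uses density maximization in the manner of Koml\'os and Szemer\'edi~\cite{KS}, sprinkling~\cite{AKS}, and hypergraph matchings for routing in expanders, as in~\cite{BM}.

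Our second ingredient is a container lemma (Lemma~\ref{lem:container}). It applies to \emph{any} edge set of which some solution uses few edges, however long that solution is. Its proof starts from Wahlstr\"om's determinant formula~\cite{Wah}. Theorem~\ref{thm:reroute} supplies the edge sets to which we apply it.

\section{Overview of Our Proofs}

\noindent\textbf{Rerouting (Section~\ref{sec:reroute}).}
We cut the middles out of many segments. This breaks $C$ into paths, which must be joined again into one cycle. Chords near the ends of the segments let us join some of the paths without using the middles. We do so in a way that frees a prescribed sparse set of middles, and these form a network for joining the other paths. After $O(\log\log k)$ rounds in which the loose ends are halved, those that remain are sparse enough to be linked through an expander. The network may have several components, but they are few enough for pigeonhole arguments to handle parity and connectivity between them.

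\medskip\noindent\textbf{Unavoidable edges (Section~\ref{sec:forced}).}
If many edges lie in every solution, Theorem~\ref{thm:reroute} forces long ladders to appear. In graphs of bounded degree, these give large sets with at most four neighbors and no terminal.

\medskip\noindent\textbf{Sparsification (Sections~\ref{sec:cont} and~\ref{sec:alg}).}
We replace all such sets by small equivalent graphs. We then find a large edge set $E'$ whose deletion creates no new ones. Hence some solution uses very few edges of $E'$, and the container lemma lets us delete most of $E'$ at a small branching cost. Repeating this step brings the number of edges close to $k$.

\section{Preliminaries}

Logarithms are binary. We omit rounding when it does not matter. For a subgraph $B$ of $G$, a \emph{$B$-path} has distinct ends in $B$ and no edge or inner vertex in $B$. A \emph{$B$-bridge} is an edge outside $B$ with both ends in $B$, or a component of $G-V(B)$ together with its edges to $B$.

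Replace each terminal by two adjacent twins and mark the edge between them. From now on, an \emph{instance} $(G,M)$ is a simple graph with a matching $M$ of $k\ge16$ marked edges. A \emph{solution} is a cycle containing $M$, the \emph{terminals} are the ends of the edges of $M$, and $m=|E(G)|$. Isolated vertices are always discarded.

\begin{lemma}\label{lem:tree}
\begin{enumerate}[(a)]
\item A connected graph with maximum degree at most $\Delta$ and at least $g$ vertices can be partitioned into connected sets of sizes between $g$ and $\Delta g$.
\item Let $A$ be a set of at least two leaves in a tree of maximum degree at most $\Delta$. There are at least $|A|/2\Delta$ disjoint paths between vertices of $A$. If $\Delta=3$ and $|A|$ is even, then disjoint paths pair up all of $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), root a spanning tree at a leaf and repeatedly cut off a minimal rooted subtree with at least $g$ vertices. Add the remainder to an adjacent set. For (b), root the tree and repeatedly cut off a minimal rooted subtree containing two vertices of $A$; it contains at most $\Delta$ of them. For the last claim, take the edges that separate $A$ into two odd sets.
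\end{proof}

Suppose that the elements of a finite set are colored independently at random. A \emph{test} consists of a color and a family of pairwise disjoint sets. Its \emph{count} is the number of these sets whose elements all receive that color. It \emph{passes} if the count lies in $[\mu/2,2\mu]$, where $\mu$ is the expected count. A test \emph{on a set} uses the family of its singletons.

\begin{lemma}\label{lem:lll}
Let $d\ge6400$. Suppose that each test involves at most $\mu\sqrt d$ elements, and that for each element the sum of $e^{-\mu/20}$ over the tests involving it is at most $1/d$. Then some coloring passes all tests.
\end{lemma}
\begin{proof}
By the Chernoff bound, a test fails with probability at most $2e^{-\mu/8}$. Apply the asymmetric Local Lemma~\cite{AS} with weights $x=e^{-\mu/20}$. The product of $1-x$ over the tests that meet a given test is at least $e^{-2\mu/\sqrt d}\ge e^{-\mu/40}$, and $2e^{-\mu/8}\le e^{-\mu/20}e^{-\mu/40}$.
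\end{proof}

\begin{proposition}[Haxell~\cite{Hax}]\label{prop:haxell}
Let $\mathcal F_1,\dots,\mathcal F_t$ be families of nonempty sets of size at most $h$. Suppose that for every nonempty $I\subseteq\{1,\dots,t\}$, no set of size at most $2h|I|$ meets all members of $\bigcup_{i\in I}\mathcal F_i$. Then there are pairwise disjoint sets $F_i\in\mathcal F_i$.
\end{proposition}

The next proposition follows from \cite[Theorem~1.2]{ALSX} by asking for a cycle through all vertices. That theorem rests on a tensor contraction bound from a 2026 manuscript of OpenAI, stated as \cite[Lemma~3.4]{ALSX}.

\begin{proposition}[\cite{ALSX}]\label{prop:ham}
\ham on undirected $N$-vertex graphs has a randomized algorithm without false positives that runs in time $2^{O(N/\log^{1/5}N)}$.
\end{proposition}

\section{The Rerouting Argument}\label{sec:reroute}

The \emph{contact graph} of a chord system has the segments as vertices and the chords as edges. When looking for a rerouting, we may delete chords and mark further edges of $C$. We derive Theorem~\ref{thm:reroute} from the following statement.

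\begin{proposition}\label{prop:core}
Let $d$ be sufficiently large, let $d\ge(\log\log N)^{1000}$, and put $Y=d\log N$. Suppose that the contact graph has a nonempty simple subgraph $G_0$ with at most $N$ vertices, at least $d|V(G_0)|$ edges, and maximum degree at most $4d$. Suppose also that
\begin{equation}\label{eq:nodense}
\text{every subgraph of $G_0$ of minimum degree at least $\sqrt d$ has at least $Y^{2000}$ vertices.}
\end{equation}
Then there is a rerouting.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:reroute} from Proposition~\ref{prop:core}]
Given a simple subgraph of the contact graph with $n$ vertices and at least $2dn$ edges, we can keep exactly $2dn$ chords and mark at most $n$ more edges so that every segment has at most $4d$ chord ends. We call this \emph{chopping to $d$}. The result has at most $2n$ vertices, at least $d$ times as many edges as vertices, and no smaller girth.

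Keep one chord for each joined pair of segments, and chop to $d_*=\lfloor c(\log\log k)^c/2\rfloor$. Let $n$ be the resulting number of vertices, and let $g=20000$. Retain each chord with probability $d_*^{-1+1/(2g)}$. There are at most $n(4d_*)^{i-1}$ cycles of length $i$, so in expectation $O(n/\sqrt{d_*})$ cycles of length at most $g$ survive. Delete an edge from each of them. Some outcome has girth greater than $g$ and at least $(d_*^{1/(2g)}-1)n$ edges. Chop it to some $d\ge d_*^{1/(3g)}$, and put $N=4k$. If $c$ is large, all hypotheses of Proposition~\ref{prop:core} hold, except possibly~\eqref{eq:nodense}.

If~\eqref{eq:nodense} fails, chop a violating subgraph to $d'=\lfloor\sqrt d/4\rfloor$. The result has at most $N'=2(d\log N)^{2000}$ vertices, and $\log N'\le d'$. By the girth bound, each of its subgraphs of minimum degree at least $\sqrt{d'}$ has at least $(\sqrt{d'}-1)^{g/2-1}\ge(d'\log N')^{2000}$ vertices. So Proposition~\ref{prop:core} applies with $d'$ and $N'$.
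\end{proof}

The rest of this section proves Proposition~\ref{prop:core}. We use the parameters
\[
\eps=d^{-1/100},\qquad \eta=10^{-5},\qquad d_1=\eps^2d/4,\qquad p=\eps^6,\qquad R=\lceil22\log Y\rceil .
\]
Note that $\log\log N\le\eps^{-1/10}$ and $R+4\le\eps^{-1/2}$.

\subsection{Parts and Junctions}

Put $f(x)=1+\log\log x/\log\log N$. Among the subgraphs of $G_0$ with at least two vertices, choose $G_1$ maximizing $|E(G_1)|/(nf(n))$, where $n=|V(G_1)|$. Delete all other chords. The density $\rho=|E(G_1)|/n$ is at least $d/2$. By maximality, $G_1$ has minimum degree at least $\rho$, so $n\ge Y^{2000}$. Also by maximality,
\begin{equation}\label{eq:small}
\text{every set of $x\le n^{1-\eta}$ segments spans at most }\Bigl(1-\frac{\eta}{2\log\log N}\Bigr)\rho x\text{ chords.}
\end{equation}

The two \emph{tails} of a segment of $G_1$ are its shortest initial and final subpaths containing $\lceil\eps d\rceil$ chord ends. The rest of the segment is its \emph{middle}. Select each segment with probability $\eps$. By Lemma~\ref{lem:lll}, there is a set $Z$ of at most $2\eps n$ segments to which every tail has at least $2d_1$ chords. We call the members of $Z$ \emph{junctions}. From now on, tails and middles are those of segments outside $Z$. An \emph{outer} chord joins a tail to a junction, and an \emph{inner} chord joins two middles. There are at least $\rho n-11\eps dn$ inner chords.

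\begin{definition}[\bf Gadgets]
A \emph{gadget} consists of a tail $x$, called its \emph{root}, three distinct junctions $z_1,z_2,z_3$ joined to $x$ by outer chords, and for each $z_i$ a sequence of $32$ further tails joined to $z_i$ by outer chords. Its $97$ tails must lie on distinct segments. Given a partition of the segments into parts, the \emph{type} of the gadget is the sequence of the parts of its tails.
\end{definition}

\begin{lemma}\label{lem:parts}
There is a nonempty set $J$ of segments outside $Z$, partitioned into at most $r=n^{2\eta}$ parts, with the following properties. Here $H$ is the graph on $J$ formed by the inner chords within parts, only tails of $J$ are considered, and some outer chords and junctions have been discarded.
\begin{enumerate}[(S1)]
\item The graph $H$ has minimum degree at least $\eps d$. For each part $P$ and each $S\subseteq P$ with $|S|\le|P|/2$, at least $|S|/\log N$ edges of $H$ join $S$ to $P\setminus S$.
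\item Every tail and every junction has at least $d_1$ outer chords.
\item Every type that occurs is the type of at least $\sqrt n$ gadgets.
\item However the parts are divided into two nonempty groups, some junction has outer chords to both groups.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with one part containing all segments of $G_1$ outside $Z$. As long as possible, apply the first applicable rule below. A removed segment loses its chords.
\begin{enumerate}
\item Remove a part with at most $n^{1-\eta}$ segments.
\item Remove a segment whose degree in $H$ is less than $\eps d$.
\item If $S\subseteq P$ violates (S1), make $S$ a new part. The set $P\setminus S$ keeps the name $P$.
\item Discard a junction with fewer than $d_1$ outer chords, together with these chords.
\item If a type occurs, but fewer than $\sqrt n$ times, discard the outer chords of its gadgets.
\item Remove a segment having a tail with fewer than $d_1$ outer chords.
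\end{enumerate}
A segment moves to a new part at most $\log n$ times. Hence Rule~3 loses at most $n$ inner chords in total, and at most $1+n^\eta\log n\le r$ names survive Rule~1 when they are created. A type emptied by Rule~5 never occurs again, because a gadget changes type only by acquiring a new name. Therefore Rules~4 and~5 discard at most $2\eps nd_1+99\sqrt n\,r^{97}\le3\eps nd_1$ outer chords. A tail that triggers Rule~6 has lost at least $d_1$ chords in this way, so that rule removes at most $3\eps n$ segments.

It follows that Rules~2--6 lose $O(\eps dn)$ inner chords. If nothing remained, then~\eqref{eq:small} would give $\rho n-O(\eps dn)\le(1-\eta/(2\log\log N))\rho n$. This is false, since $\rho\ge d/2$ and $\eps\log\log N\le\eps^{9/10}$. So the final structure is nonempty and satisfies (S1)--(S3). Call two parts adjacent if some junction has outer chords to both, and keep one connected component. This gives (S4). It preserves the other properties, because all parts of a gadget lie in the same component.
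\end{proof}

Split the middle of each segment of $J$ into two subpaths, its \emph{halves}, each incident with at least $d_1$ chords of $H$. Each tail is followed by its own half.

\subsection{Coloring}

The \emph{local sets} are the $H$-neighbors of a half, the junctions adjacent to a tail, and the segments adjacent to a junction. Each local set has between $d_1$ and $4d$ elements, and each segment belongs to $O(d)$ of them. A segment lies in at most $100(4d)^{100}\le n^{0.09}$ gadgets. By (S3), we can therefore fix $n^{0.4}$ gadgets of each occurring type that share no segment or junction.

\medskip\noindent\textbf{First round.}
Give each segment of $J$ the color $X$ with probability $p$, and leave all other segments blank. Test $X$ on each local set contained in $J$, and test blank on each fixed family of gadgets. The expectations are at least $d^{0.9}$ for local sets and $\Omega(n^{0.4})$ for gadgets, and there are at most $r^{97}\le n$ types. So Lemma~\ref{lem:lll} applies. Fix a coloring that passes these tests.

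Every segment of $J$ has at least $\sqrt d$ neighbors of color $X$ in $H$. By~\eqref{eq:nodense} and Lemma~\ref{lem:tree}(a), we can partition this color class into connected \emph{clusters} of sizes between $Y^3$ and $4dY^3$. Assign every other segment of $J$ to an adjacent cluster. A cluster together with its assigned segments is a \emph{territory}; it has at most $Y^5$ segments.

Let $\mathcal S$ be a nonempty set of at most half of the territories of a part. By (S1), at least $Y^3|\mathcal S|/\log N$ edges of $H$ leave their union. Fix a matching of $Y|\mathcal S|$ such edges.

\medskip\noindent\textbf{Second round.}
Give each blank segment of $J$ one of the colors $0,1,\dots,R,a,b$ with probability $p$ each. Otherwise color it \emph{helper} or \emph{spare}, with equal probabilities. Color each junction helper with probability $\eps^3$, and spare otherwise. We use three kinds of tests.
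\begin{itemize}
\item Test each applicable color on the blank elements of each local set.
\item Test spare on the blank gadgets of each fixed family.
\item For each $\mathcal S$, test color $0$ on the family that contains, for each edge of its matching, the set of blank ends of that edge.
\end{itemize}
The first two kinds are estimated as before. A test of the third kind has $\mu\ge p^2Y|\mathcal S|=d^{0.88}|\mathcal S|\log N$, and there are at most $N^i$ sets $\mathcal S$ of size $i$. So Lemma~\ref{lem:lll} applies again, and we fix a coloring that passes all tests.

We call $X,0,\dots,R,a,b$ the \emph{network colors}. A \emph{node} consists of a cluster and the segments of color $0$ in its territory, so it is connected in $H$. For a part $P$, let $K_P$ be the graph of its nodes, with the adjacency inherited from $H$. The tests give the following.
\begin{enumerate}[(C1)]
\item Every half has at least $\sqrt d$ neighbors of each network color. By~\eqref{eq:nodense}, every component of such a color class in $H$ has at least $Y^{2000}$ segments.
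\item A junction is adjacent to at least $d_1/12$ helper segments and to at most $8(R+4)pd$ network segments. A tail is adjacent to between $\eps^3d_1/2$ and $8\eps^3d$ helper junctions.
\item Every occurring type has at least $n^{0.3}$ disjoint gadgets that are entirely spare.
\item Every set $\mathcal S$ of at most half of the nodes of $K_P$ has at least $Y^{-5}|\mathcal S|$ neighbors outside $\mathcal S$.
\end{enumerate}

\subsection{Closing Paths Within a Part}

Fix a part $P$. Partition each of its color classes $a$ and $b$ into connected \emph{cells} of sizes between $Y^{20}$ and $4dY^{20}$. A cell is incident with at most $Y^{22}$ edges of $H$.

\begin{lemma}\label{lem:link}
For any disjoint pairs of cells, there are disjoint paths in $K_P$, one for each pair, from a node adjacent to its first cell to a node adjacent to its second cell.
\end{lemma}
\begin{proof}
Let $q=|V(K_P)|$ and $\varphi=Y^{-5}$. We apply Proposition~\ref{prop:haxell} to the paths with at most $Y^6$ nodes. Let $I$ be a nonempty set of pairs, and let $D$ be a set of at most $2Y^6|I|$ nodes. Since $|I|\le|P|/Y^{20}\le q/Y^{15}$, we have $|D|\le\varphi q/100$.

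Choose a maximal set $U$ of nodes outside $D$ with $|U|\le q/2$ and $|N(U)\setminus D|\le\varphi|U|/2$, where $N(U)$ is the set of outside neighbors of $U$. By (C4), $|U|\le2|D|/\varphi$. So $D'=D\cup U\cup N(U)$ has at most $4|D|/\varphi$ nodes. By maximality, each set $S$ outside $D'$ with $|S|\le q/4$ has at least $\varphi|S|/2$ neighbors outside $D'$. By (C4), each set of size between $q/4$ and $q/2$ has at least $\varphi q/5$ neighbors outside $D$. Thus any node outside $D'$ reaches more than $q/2$ nodes of $K_P-D$ in $O(\varphi^{-1}\log N)$ steps. Any two such nodes are therefore joined in $K_P-D$ by a path with at most $Y^6$ nodes.

The segments in the nodes of $D'$ have at most $32dY^{16}|I|<Y^{20}|I|$ neighbors in $H$, and every segment of a cell has a neighbor of color $X$. Hence fewer than $|I|$ cells have all their adjacent nodes in $D'$. Some pair in $I$ contains no such cell, and it has a path avoiding $D$.
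\end{proof}

\begin{lemma}\label{lem:close}
Let $A$ be a nonempty set of tails of non-network segments of $P$, and let $M_A$ be any perfect matching on $A$. There are disjoint paths that pair up the inner ends of these tails and form a single cycle with $M_A$. Their inner vertices lie in middles of $P$, and each of them uses a chord.
\end{lemma}
\begin{proof}
Regard the edges of $M_A$ as paths. We extend and join these paths, and call their current ends \emph{tokens}. Initially every token \emph{waits} at its tail, and is assigned to a cell of color $a$ adjacent to its half. At most $Y^{22}$ tokens are assigned to one cell.

Give each component of each of the colors $1,\dots,R$ its own adjacent cell of color $b$. This is possible by Hall's theorem: by (C1), any $t$ components contain at least $tY^{2000}$ segments, each adjacent to a cell of color $b$.

For $i=1,\dots,R$, do the following. Form the multigraph whose vertices are the cells and whose edges are the current paths. Orient it so that a vertex of degree $t$ has in-degree at least $\lfloor t/2\rfloor$, and activate the waiting tokens that are heads of edges. Extend each active token along its half and across a chord to a segment of color $i$. If a component of color $i$ receives an odd number of tokens, add a chord to its own cell of color $b$. The middles and chords of the component form a connected graph, and all degrees are at most three because the chords are disjoint. By Lemma~\ref{lem:tree}(b), the added chords can be paired by disjoint paths through the component. A token that arrives in a cell of color $b$ is assigned to that cell and no longer waits.

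Each path has at most one active end, so no cycle is created. A cell with $t$ waiting tokens retains at most $\lceil t/2\rceil$ of them. After $R$ rounds, the tokens are therefore assigned to distinct cells. Pair them so that the current paths form one cycle. By Lemma~\ref{lem:link}, we can realize these pairs through the unused halves, the cells and the nodes.
\end{proof}

\subsection{Freeing the Network}

Delete the middles of all segments of $J$ from $C$. What remains is a family of disjoint paths, called \emph{strands}, which contain all marked edges. A tail is \emph{live} while it is the end of a strand.

Let $z$ be an unused junction on a strand $\Sigma$. Let $x$ and $y$ be live tails that have outer chords to $z$ and are not ends of $\Sigma$. The operation $\mathrm{join}(z;x,y)$ adds these two chords, cuts back $x$ and $y$ to them, and deletes the subpath of $z$ between them. We say that it \emph{uses} $z$ and \emph{kills} $x$ and $y$. The result is again a family of disjoint paths containing all marked edges.

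\begin{lemma}\label{lem:free}
Some sequence of joins kills all tails of network segments and leaves an even number of live tails in each part. It touches at most $98$ spare gadgets for each type.
\end{lemma}
\begin{proof}
By (C2) and Hall's theorem, we can give each tail of a network segment three adjacent helper junctions of its own. Indeed, $\eps^3d_1/2\ge3\cdot8(R+4)pd$. Likewise, since $d_1/12\ge32\cdot16\eps^3d$, we can give each helper junction $32$ adjacent helper segments of its own. Thus the tails to be killed are the roots of gadgets that share no tail or junction. Call these gadgets \emph{pending}.

Two gadgets are \emph{compatible} if no strand joins a tail of one to a tail of the other. In a family of disjoint gadgets, each is incompatible with at most $97$ others. Take a pending gadget and a compatible pending gadget of the same type. If there is none, take a compatible untouched spare gadget of that type instead. The latter happens only when at most $98$ pending gadgets of the type remain, so at most $98r^{97}$ times in total, and (C3) provides the spare gadget. It suffices to kill both roots while killing the same positions in the two gadgets.

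Denote the roots by $x,x'$ and the junctions by $z_i,z_i'$. Call a strand \emph{critical} if it ends in a root or contains one of the six junctions. There are at most eight such strands. For each $i$, choose two of the $32$ positions at $z_i$, so that the twelve chosen tails of the two gadgets lie on distinct non-critical strands. This can be done greedily: critical strands exclude at most $16$ positions, and earlier choices at most $15$. To \emph{fire} $i$ is to perform the joins at $z_i$ and $z_i'$ with their chosen tails.

If the strand of $x$ contains one of the six junctions, fire the index of the junction nearest to $x$. Then do the same for $x'$ and the junctions that are still unused. These joins only cut critical strands and extend the pieces by non-critical ones. So now $x$ and $x'$ lie on different strands, neither of which contains an unused junction of the two gadgets. Some index $i$ has not been fired. Let $y,y'$ be the tails at one of its chosen positions, and perform $\mathrm{join}(z_i;x,y)$ and $\mathrm{join}(z_i';x',y')$.
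\end{proof}

Let $\Gamma$ be the multigraph whose vertices are the parts and whose edges are the strands. After Lemma~\ref{lem:free}, all its degrees are even.

\begin{lemma}\label{lem:connect}
Further joins make $\Gamma$ connected and keep its degrees even.
\end{lemma}
\begin{proof}
We show how to reduce the number of components by two joins in spare gadgets. This is needed at most $r$ times, so each occurring type always has $\Omega(n^{0.3})$ disjoint untouched spare gadgets.

Suppose that $\Gamma$ is disconnected. By (S2) and (S4), some gadget has its root and its first further tail at $z_1$ in different components. Consider the untouched spare gadgets of its type. In each of them, let $\Sigma$ be the strand containing $z_1$. Choose a tail $x$ of the gadget at $z_1$ that lies outside the component of $\Sigma$. Choose another tail $y$ at $z_1$ that lies neither on $\Sigma$ nor on the strand of $x$. Orient all strands arbitrarily, and record the following data:
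\begin{itemize}
\item the positions of $x$ and $y$, and the order of their chords along $\Sigma$;
\item the parts $U,V$ in which $\Sigma$ starts and ends;
\item the parts $P_x,P_y$ containing the other ends of the strands of $x$ and $y$.
\end{itemize}
There are $O(r^4)$ possible records, so at least $n^{0.2}$ gadgets have the same record. Among them, either $n^{0.1}$ have the same $\Sigma$, or $n^{0.1}$ have pairwise different $\Sigma$. Since a strand has only two ends, we can greedily choose three of these whose strands are all distinct, apart from the common $\Sigma$ in the first case. Perform $\mathrm{join}(z_1;x,y)$ in two of the three. All degrees remain even.

The strands of the killed tails have parallel copies in $\Gamma$, supplied by the third gadget. If the three strands $\Sigma$ are different, the two that are cut also have a parallel copy. A new strand then joins $P_x$ to $U$ or $V$. If $\Sigma$ is common, assume by symmetry that the chord of $x$ comes first. Then the new strands are $UP_x$, $P_xP_y$ and $P_yV$, so $U$ stays connected to $V$. In both cases no component splits, and the component of $x$ merges with that of $\Sigma$.
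\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Apply Lemmas~\ref{lem:free} and~\ref{lem:connect}. An Euler tour of $\Gamma$ pairs the live tails within each part, so that the strands and these pairs form one cycle. Treat the parts one at a time. Deleting the pairs of a part $P$ leaves paths that define a perfect matching on the live tails of $P$. Replace the deleted pairs by the paths from Lemma~\ref{lem:close}. After the last part we have a cycle of the chord system that contains all marked edges and a chord.
\end{proof}

\section{Edges That Lie in Every Solution}\label{sec:forced}

A \emph{square} of a chord system is a cycle formed by two non-crossing chords and two arcs of $C$ that contain no marked edge and no other chord end. A chord lies in at most one square on each side.

\begin{lemma}\label{lem:squares}
There is a function $D(k)=(\log\log k)^{O(1)}$ such that, in a chord system with $k\ge16$ marked edges and no rerouting, all but at most $kD(k)$ chords lie in two squares.
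\end{lemma}
\begin{proof}
A chord within one segment gives a rerouting, and so do two crossing chords between the same two segments. Hence neither occurs.

Orient $C$. For a segment $s$, list in order the segments to which its chords lead. Suppose that this list has a subsequence $s_1s_2s_1s_2$, where $s,s_1,s_2$ appear in this cyclic order. Let the four chords be $p_iq_i$, with $p_1,\dots,p_4$ in order on $s$. The remaining ends then follow in the order $q_3,q_1,q_4,q_2$. Delete the arcs $p_1p_2$, $p_3p_4$, $q_3q_1$ and $q_4q_2$, and add the four chords. The result is a single cycle, visiting $p_1,q_1,q_4,p_4,q_3,p_3,p_2,q_2$, and so it is a rerouting.

Therefore no list contains an alternation of length five between two symbols. By the theorem of Hart and Sharir~\cite{HS}, such a list on $q$ symbols has $O(q\alpha(q))$ maximal constant runs, where $\alpha$ is the inverse Ackermann function. By Theorem~\ref{thm:reroute}, there are $k(\log\log k)^{O(1)}$ runs in total. A chord that is neither first nor last in its run, at either of its ends, lies in two squares.
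\end{proof}

\begin{lemma}\label{lem:paths}
Let $B$ be a subgraph of a graph of maximum degree at most $\Lambda$. Let $U_1,\dots,U_t\subseteq V(B)$ be disjoint, and suppose that for each $i$ some $B$-path starts at $u_i\in U_i$ and ends outside $U_i$. Then there are a set $I$ of $\Omega(t/\Lambda^2)$ indices and disjoint $B$-paths $P_i$, $i\in I$, such that $P_i$ starts at $u_i$ and ends outside $\bigcup_{i'\in I}U_{i'}$.
\end{lemma}
\begin{proof}
If several of the paths pass through one component of $G-V(B)$, apply Lemma~\ref{lem:tree}(b) to a spanning tree of that component together with their first edges. Altogether we obtain $t/2\Lambda$ internally disjoint paths, each starting at its own $u_i$ and ending outside $U_i$. Two of them conflict if they end at the same vertex, or if one ends in the starting set of the other. The conflict graph has average degree $O(\Lambda)$, so it has an independent set of size $\Omega(t/\Lambda^2)$.
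\end{proof}

Fix a constant $L$. A \emph{pocket} is a set of at least $L$ non-terminal vertices with at most four neighbors outside the set.

\begin{lemma}\label{lem:forced}
Let $(G,M)$ be a yes-instance of maximum degree at most $\Lambda$, and let $F$ be a set of unmarked edges contained in every solution. If $Q\subseteq V(G)$ meets every pocket, then $|F|=O\bigl(\Lambda^4(kD(k)+|Q|)\bigr)$.
\end{lemma}
\begin{proof}
Fix a solution $C$.

\emph{Rungs.} A \emph{stretch} is a subpath of a segment that has at least $L$ vertices and is preceded and followed by edges of $F$. Choose at least $|F|/L-k$ disjoint stretches. If no $C$-path joins a stretch to the rest of $C$, then the stretch and the components of $G-V(C)$ attached to it form a pocket. These pockets are disjoint, so there are at most $|Q|$ of them. Lemma~\ref{lem:paths} gives
\[
t_1=\Omega\bigl((|F|/L-k-|Q|)/\Lambda^2\bigr)
\]
disjoint $C$-paths, which we call \emph{rungs}. Each rung has an end, its \emph{source}, in a stretch that contains no other end of a rung. View the rungs as chords. A rerouting that uses a rung omits one of the two arcs at its source, and so omits an edge of $F$. Hence there is no rerouting.

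\emph{Ladders.} A \emph{ladder} is the union of eight consecutive squares. It has nine rungs, numbered in order, and two \emph{rails} on $C$. Its \emph{core} is the union of the squares between rungs $3$ and $7$. Every square contains an edge of $F$. By Lemma~\ref{lem:squares}, there are at least $t_1/9-kD(k)$ disjoint ladders. Let $B$ be the union of $C$ and all rungs. An \emph{exit} of a ladder is a $B$-path from its core to a vertex outside the ladder.

\emph{Ladders without exits.} Let $B'$ be the union of such a ladder and all $B$-bridges attached to its core. Call the ends of rung $1$ the left pair, and those of rung $9$ the right pair. Outside the rails, $C$ consists of an arc joining the left pair and an arc joining the right pair. So any two disjoint left--right paths in $B'$ give a solution.

Choose edges $e_1,e_2\in F$ in the squares $(3,4)$ and $(6,7)$, respectively. By Menger's theorem, some vertex $v_i$ meets all left--right paths of $B'-e_i$. It lies in the square of $e_i$, on the other rail. Let $W$ consist of the vertices of $B'-\{v_1,v_2\}$ that can be reached neither from the left pair in $B'-e_1-v_1$, nor from the right pair in $B'-e_2-v_2$. The set $W$ contains the stretch at the source of rung $5$, and meets the ladder only in its core. All edges of $G$ incident with $W$ lie in $B'$. Each outside neighbor of $W$ is $v_1$, $v_2$, or is reached through $e_1$ or $e_2$. So $W$ is a pocket. Different ladders give disjoint pockets, and thus at most $|Q|$ ladders have no exit.

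\emph{Ladders with exits.} By Lemma~\ref{lem:paths}, we can select
\[
t_2=\Omega\bigl((t_1/9-kD(k)-|Q|)/\Lambda^2\bigr)
\]
ladders with disjoint exits that end outside all selected ladders. We turn the exits into $C$-paths, losing a constant factor in $t_2$. If at least two exits end in the interior of one rung, join them in consecutive pairs along the rung, deselect one ladder from each pair, and drop the other exits that end on this rung. On every other rung, keep at most one of the exits that end there. Deselect the ladders whose exits were dropped. Each rung now contains at most one end of an exit, and we extend that end along the rung to $C$.

Consider the chord system formed by the exits and by rungs $2$ and $8$ of the selected ladders. Suppose that it has a rerouting $C'$. The stretches at the sources of these rungs contain no other chord end, so $C'$ uses none of the rungs. Hence it uses the exit of some selected ladder, and it uses no other chord with an end in that ladder. It therefore omits one rail from the start of the exit to beyond rung $1$ or rung $9$. In particular, it avoids all vertices on one side of the square $(1,2)$ or $(8,9)$. The edge of $F$ in this square lies on the other side, which is then a subpath of $C'$. Replacing that side by the rest of the square gives a solution that misses an edge of $F$, a contradiction.

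So Lemma~\ref{lem:squares} applies to this chord system. Between rungs $2$ and $8$ of a selected ladder, one rail has one chord end and the other has none. Thus rung $2$ is not in two squares, and $t_2=O(kD(k))$. The bound on $|F|$ follows.
\end{proof}

\section{Containers}\label{sec:cont}

\begin{lemma}\label{lem:container}
Let $\lambda$ be sufficiently large, let $(G,M)$ have $m\le k\lambda^{600}$ edges, let $E'$ be a set of unmarked edges, and let $s\ge k$. In randomized time $\lambda^{O(k/\lambda)}m^{O(1)}$ we can list $\lambda^{O(k/\lambda)}$ subsets of $E'$, each of size at most $s\lambda^3$, with the following property. If some solution has at most $s$ edges in $E'$, then with probability at least $1-2m^{-3}$, some listed set contains $E(C)\cap E'$ for some solution $C$. For $\lambda\ge k$, the list has one member.
\end{lemma}
\begin{proof}
If $s\lambda^3\ge m$, output $E'$. Otherwise put $j=\lceil k/\lambda\rceil$. Since $m\le j\lambda^{601}$, there are only $\lambda^{O(j)}$ sets of at most $j$ edges.

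Give each unmarked edge $e$ a uniformly random weight $w(e)\in\{1,\dots,m^4\}$, and add $m^5$ if $e\in E'$. By the Isolation Lemma~\cite{MVV}, a yes-instance has a unique solution $C^*$ of minimum weight with probability at least $1-m^{-3}$. Assume that this is so, and write $F^*=E(C^*)\cap E'$. Under the hypothesis of the lemma, $|F^*|\le s$.

\medskip\emph{Step 1: a determinant formula.}
We work in the ring $\mathcal R=\mathbb F_2[t]/(t^{2m^6})$. The \emph{order} of an element is the least exponent in it, and $0$ has infinite order. Let $X$ be the symmetric matrix indexed by $V(G)$ with ones on the diagonal, $t^{w(e)}$ at each unmarked edge $e$, and zeros elsewhere. Its determinant is a unit; let $A=X^{-1}$.

Fix a marked edge $e_1$ and a direction on it. For $J\subseteq E'$, let $\sigma$ range over the orientations of $M\cup J$ that extend this direction. Let $A_\sigma$ be the matrix indexed by $M\cup J$ whose $(e,e')$ entry is $A[\mathrm{head}(e),\mathrm{tail}(e')]$. We claim that
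\begin{equation}\label{eq:det}
t^{w(J)}\det X\sum_\sigma\det A_\sigma=\sum_{\text{solutions }C\supseteq J}t^{w(C)}u_C,
\end{equation}
where each $u_C$ is a unit.

If two arcs share a head or a tail, then $\det A_\sigma=0$. Otherwise, by Jacobi's identity, $\det X\det A_\sigma$ is the minor of $X$ obtained by deleting the rows of the tails and the columns of the heads. This is a sum over the permutations of $V(G)$ that map each tail to its head. Among the cycles of such a permutation that avoid $e_1$, consider those that have length at least three or contain an arc of $M\cup J$. If there is one, reverse the one with the least vertex, changing $\sigma$ accordingly. This is an involution without fixed points that preserves the term, so these terms cancel. In each remaining term, the cycle through $e_1$ is a solution $C\supseteq J$, and the other cycles are loops and transpositions. Their total contribution $u_C$ has constant term $1$. This proves~\eqref{eq:det}.

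Consequently, \eqref{eq:det} has order $w(C^*)$ if $J\subseteq F^*$, and larger order otherwise.

\medskip\emph{Step 2: short vectors.}
Let $|J|=j$. Group the terms of $\det A_\sigma$ by the set $S\subseteq M$ of rows matched to columns in $J$, and the set $S'\subseteq M$ of columns matched to rows in $J$. Then $|S|=|S'|\le j$, and
\[
\det A_\sigma=\sum_{S,S'}\det A_\sigma[M\setminus S,M\setminus S']\cdot
\det\begin{pmatrix}0&A_\sigma[S,J]\\ A_\sigma[J,S']&A_\sigma[J,J]\end{pmatrix}.
\]
Let $U$ be the set of heads of $S$, and $U'$ the set of tails of $S'$. Given $(U,U')$, the first factor depends only on the orientation of $M$, and the second only on $J$ and its orientation. Define $v_J(U,U')$ as $t^{w(J)}$ times the sum of the second factor over all $2^j$ orientations of $J$. Then the left side of~\eqref{eq:det} equals $\psi(v_J)$ for an $\mathcal R$-linear map $\psi$ that does not depend on $J$. The vector $v_J$ has at most
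\[
N_j=\Bigl(\sum_{i\le j}\tbinom{2k}{i}\Bigr)^2\le(2e\lambda)^{2j}
\]
coordinates. We compute all $v_J$ in time $\lambda^{O(j)}m^{O(1)}$. We never compute $\psi$.

\medskip\emph{Step 3: a small family containing all $j$-subsets of $F^*$.}
For $K\subseteq E'$, we can find a family $\mathcal B(K)$ of at most $N_j$ of its $j$-subsets whose vectors generate those of all its $j$-subsets. To do so, choose a vector whose first coordinate has least order, use it to clear that coordinate in the others, and continue with the next coordinate. If $J=K\cap F^*$ has size $j$, then $J\in\mathcal B(K)$. Otherwise $\psi(v_J)$ would be a combination of elements of order greater than $w(C^*)$.

Choose $K$ by including each edge of $E'$ with probability $\theta=j/2s$. A fixed $j$-subset of $F^*$ equals $K\cap F^*$ with probability at least $\theta^j(1-\theta)^s\ge(\theta/e)^j$. Let $\mathcal H$ be the union of the families $\mathcal B(K)$ over $\lceil(e/\theta)^j(j+3)\ln m\rceil$ independent choices. With probability at least $1-m^{-3}$, it contains every $j$-subset of $F^*$. Moreover,
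\[
\beta:=j\,|\mathcal H|^{1/j}=O(s\lambda^2\log\lambda),
\]
where we used $\ln m\le\ln j+601\ln\lambda$.

\medskip\emph{Step 4: the list.}
Let $\deg(F)$ be the number of members of $\mathcal H$ that contain $F$. For each $F\subseteq E'$ with $|F|<j$, output $K_F=F$ if $\deg(F)=0$, and otherwise
\[
K_F=F\cup\{e\in E'\setminus F:\ \deg(F\cup\{e\})\ge(j/\beta)\deg(F)\}.
\]
Since $\sum_{e\notin F}\deg(F\cup\{e\})\le j\deg(F)$, we have $|K_F|\le j+\beta\le s\lambda^3$. Since $j-1\le k/\lambda$, the list has the required length.

If $|F^*|<j$, then $F^*\subseteq K_{F^*}$. Otherwise, suppose that no listed set contains $F^*$. Start with $F=\emptyset$, and $j$ times add an edge of $F^*\setminus K_F$ to $F$. The final set has degree less than $|\mathcal H|(j/\beta)^j=1$. But it is a $j$-subset of $F^*$, so it belongs to $\mathcal H$, a contradiction.
\end{proof}

\section{The Sparsification Algorithm}\label{sec:alg}

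\subsection{Reduction Rules}

\noindent\textbf{Rule 1.} Delete components without terminals, and non-terminals of degree at most one. Replace a non-terminal of degree two by an edge between its neighbors, or delete it if they are already adjacent.

\medskip
The second rule is protrusion replacement~\cite{Meta}, arranged so that it does not increase degrees. Let $W$ be a set of non-terminals with at most eight outside neighbors. Its \emph{piece} consists of the edges incident with $W$, and the neighbors are its \emph{boundary}. The \emph{profile} of the piece records which loopless multigraphs of maximum degree at most two on the boundary can be realized by internally disjoint paths through $W$. It can be computed in polynomial time~\cite{RS}. Replacing a piece by one with the same profile preserves the answer.

There are finitely many profiles. For each, by Dickson's lemma, there are finitely many minimal vectors of boundary degrees. So there is a finite list of pieces such that every piece has the profile of a listed piece whose boundary degrees are no larger. Let the constant $\kappa$ exceed the number of edges of every listed piece.

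\medskip\noindent\textbf{Rule 2.} Replace a piece with at least $\kappa$ edges by such a listed piece.

\medskip
We can find a piece for Rule~2 by trying all boundaries. Both rules decrease $m$, neither increases the degree of an existing vertex, and new vertices have degree less than $\kappa$. We take $L=\kappa$ in the definition of a pocket.

\begin{lemma}\label{lem:thin}
Let $\Lambda\ge D(k)$ be sufficiently large. Suppose that neither rule applies, that $m\ge k\Lambda^2$, and that the vertices of degree greater than $\Lambda$ have total degree at most $3k\Lambda$. In polynomial time we can find a set $E'$ of at least $m/(800\Lambda^2)$ unmarked edges such that, if there is a solution, then some solution has at most $k\Lambda^6$ edges in $E'$.
\end{lemma}
\begin{proof}
Let $S$ consist of the terminals and the vertices of degree greater than $\Lambda$. Both $|S|$ and the number of edges incident with $S$ are at most $h=5k\Lambda$. So $G-S$ has at most $h$ components. Partition each of them into connected \emph{blocks} of sizes between $100$ and $100\Lambda$, taking a smaller component as a single block. Each vertex of $S$ is a block too. Non-terminals have degree at least three, so $G-S$ has at most $2m/3$ vertices, and there are $q\le m/150+2h$ blocks.

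Contract the blocks to obtain a simple graph. By the theorem of Nagamochi and Ibaraki~\cite{NI}, we can find a spanning subgraph with at most $5q$ edges in which the ends of every omitted edge are joined by five internally disjoint paths. Protect one edge of $G$ for each edge of this subgraph. Protect also a spanning tree of each block and all edges incident with $S$. At most $0.7m+11h\le3m/4$ edges are protected. Among the others, greedily choose $E'$ so that each block is incident with at most one edge of $E'$. A block outside $S$ is incident with at most $100\Lambda^2$ edges, so $|E'|\ge m/(800\Lambda^2)$.

Suppose that $W$ is a pocket of $G-E'$, with neighborhood $S'$. If an edge of $E'$ is incident with no block that meets $S'$, then its ends are connected by protected edges in $G-S'$. Hence at most four edges of $E'$ join $W$ to vertices outside $W\cup S'$. So $W$ has at most eight neighbors in $G$, and Rule~2 applies. This contradiction shows that $G-E'$ has no pocket.

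Let $C$ be a solution for which $F=E(C)\cap E'$ is as small as possible. Obtain $G^*$ from $G$ by deleting $E'\setminus F$, and deleting all edges outside $C$ that are incident with a vertex of degree greater than $\Lambda$. Let $Q$ be the set of ends of the latter edges, so $|Q|\le6k\Lambda$. The graph $G^*$ has maximum degree at most $\Lambda$, and each of its solutions contains $F$. A pocket of $G^*$ that avoids $Q$ would be a pocket of $G-E'$. Lemma~\ref{lem:forced} therefore gives $|F|=O(k\Lambda^5)$, which is at most $k\Lambda^6$.
\end{proof}

\subsection{The Algorithm}

To \emph{branch} on $(E',s,\lambda')$, we apply Lemma~\ref{lem:container} with parameter $\lambda'$. For each listed set $K$, we continue with the graph $G-(E'\setminus K)$. In each branch, we repeat the following phase while $m>k\lambda^{700}$.

\begin{itemize}
\item Step 1. Set $\Lambda=(m/k)^{1/100}$. This value stays fixed during the phase.
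\item Step 2. Let $E_h$ denote the current set of unmarked edges incident with vertices of degree greater than $\Lambda$. While $|E_h|>k\Lambda$, branch on $(E_h,\,6|E_h|/\Lambda,\,\Lambda^{1/6})$.
\item Step 3. Apply Rules 1 and 2 exhaustively. If $m\le k\Lambda^{50}$, end the phase. Otherwise compute $E'$ by Lemma~\ref{lem:thin}, branch on $(E',\,k\Lambda^6,\,\Lambda^3)$, and repeat Step~3.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Choose $c$ so that $\lambda\ge D(k)$ and $\lambda$ is sufficiently large. In every phase we have $\Lambda\ge\lambda^7$ and $m\le k\Lambda^{100}$, so the size condition of Lemma~\ref{lem:container} holds.

In Step~2 there are at most $(2|E_h|+2k)/\Lambda\le3|E_h|/\Lambda$ vertices of degree greater than $\Lambda$. So every solution has at most $6|E_h|/\Lambda$ edges in $E_h$. Each branching multiplies $|E_h|$ by at most $6/\sqrt\Lambda$, so there are $O(1)$ branchings. Afterwards these vertices have total degree at most $3k\Lambda$, and this stays true in Step~3.

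In Step~3, a listed set has at most $k\Lambda^{15}\le|E'|/2$ edges. Each branching thus multiplies $m$ by at most $1-1/(1600\Lambda^2)$, and there are $O(\Lambda^2\log\Lambda)$ branchings. The logarithm of the number of branches created in one phase is therefore
\[
O\Bigl(\frac{k\log\Lambda}{\Lambda^{1/6}}\Bigr)+O(\Lambda^2\log\Lambda)\cdot O\Bigl(\frac{k\log\Lambda}{\Lambda^{3}}\Bigr)=O(k/\Lambda^{1/7}).
\]
The next phase has parameter at most $\sqrt\Lambda$. So along any branch these quantities sum to $O(k/\lambda)$. This gives the bounds on the number of final instances and on the running time.

A no-instance produces only no-instances. For a yes-instance, a branching on a graph with $m$ edges loses all solutions with probability at most $2m^{-3}$. The values of $m$ strictly decrease along a branch and exceed $16$. So some final instance is a yes-instance with probability at least $0.9$.

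It remains to turn a final instance into one of \ham, with linear growth. Subdivide each marked edge, and replace every edge by two opposite arcs. Let $v_1,\dots,v_q$ be the original vertices. Replace $v_i$ by a path $v_i^-v_i^0v_i^+$ with arcs in both directions, where the old arcs enter $v_i^-$ and leave $v_i^+$. Replace one subdivision vertex by a directed path $c_0\cdots c_q$, and add the arcs $c_{i-1}v_i^+$ and $v_i^-c_i$ for every $i$. A Hamiltonian cycle traverses the path of $v_i$ either forwards, between two old arcs, or backwards, between $c_{i-1}$ and $c_i$. So the digraph is Hamiltonian exactly when the instance has a solution. The standard replacement of each vertex by a path on three vertices makes it undirected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k$ is bounded by a constant, use~\cite{BHT}. Otherwise apply Theorem~\ref{thm:sparse} with $\lambda=\log^\delta k$, and run the algorithm of Proposition~\ref{prop:ham} on every output graph. Each run takes time $2^{O(k\log^{700\delta-1/5}k)}$. Since $701\delta\le1/5$, the total time is $2^{O(k/\log^\delta k)}n^{O(1)}$. There are no false positives, and a constant number of repetitions makes the error probability at most $1/3$.
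\end{proof}

\section{Conclusion}

We reduced \tcycle on arbitrary graphs to \ham on graphs whose size is almost linear in the number of terminals. Given the recent algorithms for \ham, this yields a subexponential FPT algorithm. We made no attempt to optimize the constants, and the running time is far above the $2^{O(\sqrt k\log k)}n$ known for planar graphs.

Several questions remain. Does Theorem~\ref{thm:reroute} hold with $O(k)$ pairs of segments? Can the reduction be derandomized? Randomness enters the algorithm only in Lemma~\ref{lem:container}. Finally, the algorithm of~\cite{BHT} finds a \emph{shortest} cycle through the terminals, whereas our reroutings may lengthen the cycle. We do not know whether that problem admits a subexponential FPT algorithm.

\begin{thebibliography}{99}
\bibitem{ALSX} Ajaykrishnan E~S, D.~Lokshtanov, S.~Saurabh and J.~Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406, 2026.
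\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi. Largest random component of a $k$-cube. \emph{Combinatorica} 2, 1982.
\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}. Wiley, 4th edition, 2016.
\bibitem{BHT} A.~Bj\"orklund, T.~Husfeldt and N.~Taslaman. Shortest cycle through specified elements. In \emph{SODA}, 2012.
\bibitem{Meta} H.~L. Bodlaender, F.~V. Fomin, D.~Lokshtanov, E.~Penninkx, S.~Saurabh and D.~M. Thilikos. (Meta) kernelization. \emph{J. ACM} 63, 2016.
\bibitem{BM} M.~Buci\'c and R.~Montgomery. Towards the Erd\H{o}s--Gallai cycle decomposition conjecture. \emph{Adv. Math.} 437, 2024.
\bibitem{Dirac} G.~A. Dirac. In abstrakten Graphen vorhandene vollst\"andige 4-Graphen und ihre Unterteilungen. \emph{Math. Nachr.} 22, 1960.
\bibitem{FHW} S.~Fortune, J.~Hopcroft and J.~Wyllie. The directed subgraph homeomorphism problem. \emph{Theoret. Comput. Sci.} 10, 1980.
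\bibitem{GRZ} H.~Gahlawat, A.~Rathod and M.~Zehavi. (Almost-)optimal FPT algorithm and kernel for $T$-Cycle on planar graphs. arXiv:2504.19301, 2025.
\bibitem{HS} S.~Hart and M.~Sharir. Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes. \emph{Combinatorica} 6, 1986.
\bibitem{Hax} P.~E. Haxell. A condition for matchability in hypergraphs. \emph{Graphs Combin.} 11, 1995.
\bibitem{Kaw} K.~Kawarabayashi. An improved algorithm for finding cycles through elements. In \emph{IPCO}, 2008.
\bibitem{KS} J.~Koml\'os and E.~Szemer\'edi. Topological cliques in graphs II. \emph{Combin. Probab. Comput.} 5, 1996.
\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani and V.~V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem{NI} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica} 7, 1992.
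\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors XIII: The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.
\bibitem{Tho} C.~Thomassen. Independent dominating sets and a second Hamiltonian cycle in regular graphs. \emph{J. Combin. Theory Ser. B} 72, 1998.
\bibitem{Wah} M.~Wahlstr\"om. Abusing the Tutte matrix: An algebraic instance compression for the $K$-set-cycle problem. In \emph{STACS}, 2013.
\end{thebibliography}

\end{document}
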